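\documentclass[a4paper]{amsart}
\usepackage{amssymb,hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\ca}{C*-algebra}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Off}{Off}
\DeclareMathOperator{\dist}{dist}

\newtheorem{lma}{Lemma}[section]
\newtheorem{thm}[lma]{Theorem}
\newtheorem{cor}[lma]{Corollary}
\newtheorem{prp}[lma]{Proposition}
\newtheorem{thmIntro}{Theorem}
\renewcommand{\thethmIntro}{\Alph{thmIntro}}
\theoremstyle{definition}
\newtheorem{dfn}[lma]{Definition}
\newtheorem{rmk}[lma]{Remark}
\newtheorem{exa}[lma]{Example}
\newtheorem{qst}[lma]{Question}
\numberwithin{equation}{section}

\title{The L'vov--Kaplansky and Waring problems for C*-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 46L05, 16R10. Secondary 46L35, 47B47.}

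\begin{document}

\begin{abstract}
We prove the analog of the L'vov--Kaplansky conjecture for all finite, unital, simple, exact, Jiang-Su-stable \ca{s} and for the reduced \ca{s} of nonabelian free groups: the image of a nonzero multilinear polynomial is either the whole algebra or the space of elements on which all traces vanish.
In particular, every element is a single product of two commutators.

For arbitrary nonconstant polynomials $f$ and $g$, we show that every nonscalar element not excluded by traces is a value of $f$ plus a value of $g$.
Both results rest on a version of Fillmore's theorem on prescribed diagonals that requires no projections.
\end{abstract}

\maketitle

\section{Introduction}

The image of a noncommutative polynomial $f\in\CC\langle x_1,\ldots,x_m\rangle$ on a unital algebra $A$ is the set $f(A):=\{f(x)\colon x\in A^m\}$.
Its linear span is usually easy to find, but the image itself is not.
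The \emph{L'vov--Kaplansky conjecture} predicts that the two agree if $f$ is multilinear and $A$ is a matrix algebra; see \cite{KBMRY20}.
For general $f$, the \emph{noncommutative Waring problem} of Bre\v{s}ar \cite{Bre20} asks how many values are needed to represent an element of the span.

Both problems are now understood for matrices that are large compared to $f$.
Vitas proved the conjecture for large complex matrices \cite{Vit26}.
Following work of Bre\v{s}ar and \v{S}emrl \cite{BS23}, Bre\v{s}ar and Vol\v{c}i\v{c} showed that every large matrix of trace zero is a difference of two values of a given nonconstant polynomial \cite{BV25}.

For \ca{s} with traces, attention has centered on two polynomials.
For $[x_1,x_2]$, Ng and Robert showed that seven values suffice in pure \ca{s} whose quasitraces are traces \cite{NR16}.
Cui and Ma reduced this to one value for large classes of simple algebras of real rank zero \cite{CM26}, and they single out the Jiang-Su algebra $\cZ$ and the algebras $C^*_\lambda(\mathbb{F}_n)$ as open cases; see also \cite{Rav26}.
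For $[x_1,x_2][x_3,x_4]$, the number of values needed is the invariant $\xi(A)$ of Gardella and Thiel \cite{GT25}.
They proved that $\xi(A)\leq 6$ if $A$ contains $\cZ$ unitally, and asked for the value of $\xi(\mathcal{O}_\infty)$.

\medskip

In this paper we treat both problems for general polynomials.
We work with a class of \ca{s} that we call \emph{regular}; see Definition~\ref{dfn:Regular}.
It contains all unital, exact, $\cZ$-stable \ca{s}, hence all unital algebras covered by the Elliott classification, and it contains $C^*_\lambda(\mathbb{F}_n)$ for $n\geq2$.
We write $T(A)$ for the set of tracial states of $A$.
The following is part of Theorem~\ref{prp:LK}.

\begin{thmIntro}
\label{thmA}
Let $A$ be a simple, regular \ca{} with $T(A)\neq\emptyset$, and let $f$ be a nonzero multilinear polynomial.
\begin{enumerate}
\item
If $f$ is a sum of commutators of polynomials, then
\[
f(A)=\{a\in A\colon \tau(a)=0 \text{ for all } \tau\in T(A)\}.
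\]
\item
Otherwise, $f(A)=A$.
\end{enumerate}
In particular, $f(A)$ is a vector space.
\end{thmIntro}

Part~(2) also holds if $T(A)=\emptyset$.
Thus $\xi(A)=1$ for every simple, regular \ca, which answers \cite[Question~6.2]{GT25}.
The simplest instance of part~(1) covers the cases left open in \cite{CM26}.
Some regularity is necessary: Bre\v{s}ar, Jang and Robert \cite{BJR25} found simple, unital \ca{s} with arbitrarily large $\xi(A)$, and on these the image of $[x_1,x_2][x_3,x_4]$ is not a vector space.

Our second result needs neither multilinearity nor simplicity.
We call a polynomial \emph{cyclically constant} if it is the sum of a scalar $\alpha$ and finitely many commutators of polynomials.
An element $a\in A$ is \emph{admissible} for such a polynomial if $\tau(a)=\alpha$ for all $\tau\in T(A)$.
For all other polynomials, every element is declared admissible.
Values of $f$ are clearly admissible for $f$.
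We say that $a$ is \emph{nowhere scalar} if its image in each nonzero quotient of $A$ is not a scalar.
The following combines Theorems~\ref{prp:DegreeOne} and~\ref{prp:Waring}.

\begin{thmIntro}
\label{thmB}
Let $A$ be a regular \ca, let $a\in A$ be nowhere scalar, and let $f,g$ be nonconstant polynomials.
\begin{enumerate}
\item
We have $a\in f(A)+g(A)$ if and only if $a$ is admissible for the polynomial $f(x)+g(y)$, where $x$ and $y$ are disjoint sets of variables.
\item
If $f$ has degree one in some variable, then $a\in f(A)$ if and only if $a$ is admissible for $f$.
\end{enumerate}
\end{thmIntro}

For example, every element of trace zero in $\cZ$ is a difference of two values of any nonconstant polynomial.
One value does not suffice in general; see Remark~\ref{rmk:Sharp}.

\medskip

The matrix results mentioned above, like those of \cite{CM26}, are proved by conjugating an element into a block matrix with a convenient diagonal.
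The prototype is Fillmore's theorem \cite{Fil69}: the trace is the only restriction on the diagonals in the similarity class of a nonscalar matrix.
Neither $\cZ$ nor $C^*_\lambda(\mathbb{F}_n)$ has nontrivial projections, so no block decomposition is available.
We measure the diagonal against a self-adjoint element $h$ instead.
Let $\Off(h)$ be the linear span (not closed) of the elements $\varphi(h)y\psi(h)$, where $y\in A$ and $\varphi,\psi$ are continuous functions with disjoint closed supports.
The following is a simplified form of Theorem~\ref{prp:Fillmore}.

\begin{thmIntro}
\label{thmC}
Let $A$ be a regular \ca{} and let $a\in A$ be nowhere scalar.
Then there is a positive $h\in A$ such that, for every $d\in A$, the following are equivalent:
\begin{enumerate}
\item
The element $a$ is similar to an element of $d+\Off(h)$.
\item
We have $\tau(a)=\tau(d)$ for all $\tau\in T(A)$.
\end{enumerate}
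\end{thmIntro}

To prove this, we show in Section~\ref{sec:Limits} that rescaled conjugates of $a$ approximate all square-zero elements of small rank in a copy of $\cZ$.
In Section~\ref{sec:Diagonal} we construct one such element at which the linearized problem is solvable up to an error in a small hereditary subalgebra.
We then remove the error exactly, using the theorem of Ng and Robert.
The strategy of pushing the diagonal into a small corner and applying a commutator bound there is used, with projections, in \cite{CM26}.

In Section~\ref{sec:Equations} we use dimension drop algebras to solve linear equations with right-hand side in $\Off(h)$.
This plays the role of Rosenblum's theorem in \cite{CM26} and of \cite[Proposition~2.1]{Vit26}, and it yields Theorem~\ref{thmB} in Section~\ref{sec:Waring}.
Scalars cannot be moved by similarities, and they are treated separately in Section~\ref{sec:Multilinear}.

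\section{Limits of similarity orbits}
\label{sec:Limits}

In this section, we introduce regular \ca{s} and show that nowhere scalar elements degenerate to square-zero elements of $\cZ$; see Proposition~\ref{prp:Cone}.

\medskip

We write $\precsim$ for Cuntz subequivalence and $[b]$ for the Cuntz class of a positive element $b$.
A \ca{} is \emph{pure} if its Cuntz semigroup is almost divisible and almost unperforated.
The latter means that $(N+1)[b]\leq N[c]$ implies $[b]\leq[c]$.
Every $\cZ$-stable \ca{} is pure \cite{Ror04}.

\begin{dfn}
\label{dfn:Regular}
A unital \ca{} is \emph{regular} if its lower semicontinuous $2$-quasitraces are traces, and if it is
\begin{enumerate}
\item
$\cZ$-stable, or
\item
simple and pure, and contains a unital copy of $\cZ$.
\end{enumerate}
\end{dfn}

\begin{exa}
The condition on quasitraces holds for exact \ca{s} \cite{Haa14,BK04}.
For $n\geq 2$, the algebra $C^*_\lambda(\mathbb{F}_n)$ is simple and exact, and has a unique trace.
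It has strict comparison \cite{AGKEP25} and is therefore pure \cite{APTV24}.
It contains $\cZ$ by \cite[Proposition~4.2]{TW14}, so it is regular.
\end{exa}

We will use the following form of \cite[Theorem~1.1]{NR16}.

\begin{thm}[Ng--Robert]
\label{prp:NR}
Let $A$ be regular, let $e\in A_+$ be full, and set $B:=\overline{eAe}$.
If $r\in B$ satisfies $\tau(r)=0$ for all $\tau\in T(A)$, then $r$ is a sum of seven commutators in $B$.
\end{thm}

Indeed, the cited result applies to any element annihilated by all bounded traces of a pure \ca{} whose lower semicontinuous $2$-quasitraces are traces.
The algebra $B$ has these properties because it is stably isomorphic to $A$.
Moreover, every bounded trace $\sigma$ on $B$ extends to the bounded trace $y\mapsto\sum_j\sigma(r_jyr_j^*)$ on $A$, where $1=\sum_jr_j^*r_j$ with $r_j\in\overline{eA}$.

The algebra $\cZ$ is simple, has stable rank one and a unique trace $\tau_\cZ$, and is isomorphic to $\cZ^{\otimes\infty}$; see \cite{JS99}.
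Set $\rk(b):=\lim_n\tau_\cZ(b^{1/n})$ for positive $b$.
We need three further facts.
\begin{enumerate}
\item[(Z1)]
If $b,c$ are positive matrices over $\cZ$ with $\rk(b)<\rk(c)$, then $b\precsim c$ \cite{Ror04}.
\item[(Z2)]
If $b,c\in\cZ_+$ and $\rk(b)<\rk(c)$, then there is $z\in\cZ$ with $z^*z=b$ and $zz^*\in\overline{c\cZ c}$.
This follows from (Z1) and stable rank one \cite[Theorem~3]{CEI08}.
If $z=w|z|$ is the polar decomposition in the bidual, then approximating $z$ by invertibles gives unitaries $u_n\in\cZ$ with $u_ny\to wy$ for all $y\in\overline{b\cZ}$.
\item[(Z3)]
For coprime $p,q$, the dimension drop algebra
\[
Z_{p,q}:=\{z\in C([0,1],M_p\otimes M_q)\colon z(0)\in M_p\otimes1,\ z(1)\in1\otimes M_q\}
\]
embeds unitally into $\cZ$ in such a way that $\tau_\cZ(z)=\int_0^1\tr z(t)\,dt$; see \cite[Section~2]{Ror04} and \cite[Section~3]{RW10}.
\end{enumerate}
Throughout, $\tr$ is the normalized trace of a matrix.
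A positive contraction $h\in\cZ$ is \emph{uniform} if $\tau_\cZ(\varphi(h))=\int_0^1\varphi$ for all $\varphi\in C[0,1]$.
The coordinate function in (Z3) is an example.

For $a$ in a unital \ca, let $\cC(a)$ be the set of limits of sequences $\lambda_na_n$, where $a_n$ is similar to $a$, and where $\lambda_n>0$ and $\lambda_n\to0$.
This set is closed, and it is invariant under similarities and under multiplication by positive scalars.

\begin{lma}
\label{prp:Moves}
Let $a$ be an element of a unital \ca{} $A$.
\begin{enumerate}
\item
If $e_1,e_2\in A_+$ are orthogonal, then $e_1ae_2\in\cC(a)$.
\item
Let $y\in\cC(a)$, and let $x\in A$ satisfy $x^2=xy=yx=x^*y=xy^*=0$ and $x^*x\precsim y^*y$.
Then $x\in\cC(a)$.
\end{enumerate}
\end{lma}
\begin{proof}
(1).
Set $k:=e_1-e_2$ and $g_\pm:=\frac12((k^2+\delta)^{1/2}\pm k)$ for $\delta>0$.
Then $g_+g_-=\delta/4$, and $\frac{\delta}{4}g_+ag_+^{-1}=g_+ag_-\to e_1ae_2$ as $\delta\to0$.

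(2).
Given $r\in A$, set $p:=xr^*y^*$ and $q:=y^*yrx^*x$.
Then $p^2=yp=q^2=qp=0$, so
\[
(1+tp)y(1+tp)^{-1}=y+tpy,\qquad (1+tq)^{-1}py(1+tq)=py+tpyq.
\]
Dividing by $t$ and letting $t\to\infty$, we see that $\cC(a)$ contains $py$, and then that it contains $pyq=x\,r^*(y^*y)^2r\,x^*x$.
Since $x^*x\precsim(y^*y)^2$, we can choose $r$ so that $r^*(y^*y)^2r$ approximates $x^*x(x^*x+\delta)^{-2}$.
Letting $\delta\to0$ gives $x\in\cC(a)$.
\end{proof}

\begin{prp}
\label{prp:Cone}
Let $A$ be regular and let $a\in A$ be nowhere scalar.
Then there are a unital copy $\cZ\subseteq A$ and $\varepsilon>0$ such that $\cC(a)$ contains every $x\in\cZ$ with $x^2=0$ and $\rk(x^*x)<\varepsilon$.
\end{prp}
\begin{proof}
We first establish the following.

Claim: \emph{There are a unital copy $\cZ\subseteq A$, pairwise orthogonal $e_0,e_1,e_2\in A_+$ with $0\neq e_0\in\cZ$, and $a'$ similar to $a$, such that $e_1a'e_2$ is full.}

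In any irreducible representation the operator $a$ is not a scalar, so there are orthonormal vectors $\xi,\zeta$ with $\langle a\xi,\zeta\rangle\neq0$.

Assume that $A$ is simple.
Take any unital copy of $\cZ$, and any pairwise orthogonal, nonzero $e_0,e_1,e_2\in\cZ_+$.
By Kadison's transitivity theorem, some unitary $u\in A$ moves $\zeta$ into the range of $e_1$ and $\xi$ into the range of $e_2$.
Then $e_1uau^*e_2$ is nonzero, hence full.

Assume that $A$ is $\cZ$-stable.
In each irreducible representation, transitivity gives a self-adjoint $k\in A$ with $k\zeta=\zeta$ and $k\xi=-\xi$, and then $k_+ak_-$ is not in the kernel.
Since $A$ is unital, finitely many such elements $(k_j)_+a(k_j)_-$, for $1\leq j\leq s$, generate $A$ as an ideal.
Choose pairwise orthogonal, nonzero $f_0,\ldots,f_s\in\cZ_+$, and define elements of $A\otimes\cZ$ by
\[
e_0:=1\otimes f_0,\qquad e_1:=\sum_{j=1}^s(k_j)_+\otimes f_j,\qquad e_2:=\sum_{j=1}^s(k_j)_-\otimes f_j.
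\]
Then $e_1(a\otimes1)e_2=\sum_j(k_j)_+a(k_j)_-\otimes f_j^2$ is full.
Since $A\cong A\otimes\cZ^{\otimes\infty}$, there are isomorphisms $A\to A\otimes\cZ$ that send $a$ arbitrarily close to $a\otimes1$.
The full elements of a unital \ca{} form an open set, so the claim follows.

\medskip

Set $y:=e_1a'e_2$, which lies in $\cC(a)$ by Lemma~\ref{prp:Moves}(1).
Choose $N$ with $[1]\leq N[y^*y]$, and set $\varepsilon:=\min\{\frac{1}{N+1},\frac12\rk(e_0)\}$.
Let $x$ be as in the statement.
If $x\in\overline{e_0\cZ e_0}$, then $(N+1)[x^*x]\leq[1]\leq N[y^*y]$ by (Z1).
Hence $x^*x\precsim y^*y$, and $x\in\cC(a)$ by Lemma~\ref{prp:Moves}(2).

In general, apply (Z2) to $x^*x+xx^*$ and $e_0$.
The previous case gives $wxw^*\in\cC(a)$, and therefore $x=\lim_nu_n^*(wxw^*)u_n\in\cC(a)$.
\end{proof}

\section{Prescribing the diagonal}
\label{sec:Diagonal}

In this section, we prove a version of Fillmore's theorem for regular \ca{s}; see Theorem~\ref{prp:Fillmore}.

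\medskip

Let $h\in A$ be self-adjoint and let $S,T\subseteq\RR$ be compact.
We say that $y\in A$ has \emph{rows in $S$} if $\varphi(h)y=0$ for every continuous $\varphi$ vanishing on $S$.
It has \emph{columns in $T$} if $y^*$ has rows in $T$.
The elements with both properties form a closed subspace $A_h(S,T)$, and $\Off(h)$ is the sum of the spaces $A_h(S,T)$ with $S\cap T=\emptyset$.
Every trace vanishes on $\Off(h)$.

We need slightly more than Theorem~\ref{thmC}, namely that a short final segment of the spectrum of $h$ may be collapsed to a point.
We therefore write $h_\eta:=\min(h,1-\eta)$.

\begin{thm}
\label{prp:Fillmore}
Let $A$ be regular and let $a\in A$ be nowhere scalar.
Then there are a unital copy $\cZ\subseteq A$ and $\eta\in(0,1)$ with the following property.
If $h\in\cZ$ is uniform, and if $d\in A$ satisfies $\tau(d)=\tau(a)$ for all $\tau\in T(A)$, then $a$ is similar to an element of $d+\Off(h_\eta)$.
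\end{thm}

We fix notation for the rest of the section.
Let $\cZ$ and $\varepsilon$ be as in Proposition~\ref{prp:Cone}.
Set $M:=1001$, let $n$ be a multiple of $2M$ with $M/(100n)<\varepsilon$, and set $\eta:=1/(4n)$.
Let $h\in\cZ$ be uniform.
Cover $[0,1]$ by the intervals
\[
U_i:=\big[\tfrac{i-5/4}{n},\tfrac{i+1/4}{n}\big]\cap[0,1],\qquad 1\leq i\leq n.
\]
The \emph{core} $(\frac{i-3/4}{n},\frac{i-1/4}{n})$ of $U_i$ meets no other $U_j$.
Choose pairwise disjoint closed intervals $E_{-20},\ldots,E_n$ of length $1/(50n)$, with $E_i$ in the core of $U_i$ for $i\geq1$, and in the core of $U_1$ for $i\leq0$.
Indices $i\leq0$ are needed only in the last step, and until then all indices run from $1$ to $n$.
Set
\[
G:=\sum_{|i-j|\geq2}A_h(U_i,U_j)+\sum_{i\neq j}A_h(E_i,E_j).
\]
Among our intervals only $U_n$ meets $[1-\eta,1]$, so $G\subseteq\Off(h_\eta)$.

Choose positive contractions $\beta,e,c\in C^*(h)$ with
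\[
e\beta=\beta,\qquad ce=e,\qquad \tfrac{1}{200n}\leq\rk(\beta),\qquad\rk(c)\leq\tfrac{1}{100n},
\]
and set $B:=\overline{eAe}$.
For $-20\leq i\leq n$, (Z2) gives a partial isometry $w_i\in\cZ^{**}\subseteq A^{**}$ whose initial projection is the support projection of $c$, and such that $w_iy$ lies in $A$ and has rows in $E_i$ for all $y\in\overline{cA}$.
The $w_i$ have pairwise orthogonal ranges.

\begin{lma}
\label{prp:Linear}
There is $x\in\cZ\cap G$ with $x^2=0$ and $\rk(x^*x)<\varepsilon$ such that
\[
A=[x,A]+G+w_1Bw_1^*.
\]
\end{lma}
\begin{proof}
We begin by cutting the unit into pieces of the size of $\beta$.
Let $(\chi_i)$ be a partition of unity with $\chi_i$ supported in $U_i$, and set $c_i:=\chi_i(h)-w_icw_i^*$.
Then $c_i\geq0$, and $ew_j^*c_i=0$ for all $i,j$.
We have $\rk(c)<3\rk(\beta)$ and $\rk(c_i)\leq\frac{3}{2n}<301\rk(\beta)$.
By (Z1), we can approximate $c$ arbitrarily well by $\sum_{l=1}^3u_lu_l^*$ with $u_l\in\overline{c\cZ\beta}$, and $c_i$ by $\sum_{l=4}^{304}v_{i,l}v_{i,l}^*$ with $v_{i,l}\in\overline{c_i\cZ\beta}$.
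Set $u_0:=e$, set $v_{i,l}:=w_iu_l$ for $0\leq l\leq3$, and set $u_l:=0$ for $l\geq4$.
If the approximations are good enough, then $t:=\sum_i\sum_{l\geq1}v_{i,l}v_{i,l}^*$ is close to $1$, hence invertible.
Each $v_{i,l}$ lies in $\overline{\cZ e}$ and has rows in $U_i$, and
\begin{equation}
\label{eq:Symmetry}
vw_j^*v_{i,l}=\delta_{ij}\,vu_l\qquad\text{for all } v\in\overline{Ae}.
\end{equation}

For $0\leq l\leq304$ set $s_l:=3l+2$.
All congruences below are modulo $M$.
Define
\[
x:=\sum_{l=0}^{304}\ \sum_{j\equiv i+s_l}(-1)^jv_{i,l}w_j^*.
\]
Since $s_l\not\equiv0,\pm1$, we have $x\in G$.
Grouping the terms by the residue class of $j$ writes $x$ as a sum of $M$ elements of the form $zcz'$ with $z,z'\in\cZ$.
Hence $\rk(x^*x)\leq M\rk(c)<\varepsilon$.
By \eqref{eq:Symmetry},
\[
x^2=\sum_{l,l'}\ \sum_{k\equiv i+s_l+s_{l'}}\Big(\sum_{j\equiv i+s_l}(-1)^j\Big)(-1)^kv_{i,l}u_{l'}w_k^*.
\]
The inner sum over $j$ vanishes because $M$ is odd and $2M$ divides $n$.
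Thus $x^2=0$.

Set $R:=\overline{\beta Ae}\subseteq B$ and $H:=[x,A]+G$.

Claim: \emph{If $y\in\overline{\beta A}$ has columns in some $U_j$, and if $k\equiv i+s_l$, then $v_{i,l}y\in H+w_kRw_k^*$.}

We may assume that $|i-j|\leq1$, since otherwise $v_{i,l}y\in G$.
Set $z:=(-1)^kw_ky$.
Then $xz$ is the sum of the elements $v_{i',l'}y$ with $i'+s_{l'}\equiv i+s_l$.
Such a term lies in $G$ unless $|i'-j|\leq1$.
In that case $|i'-i|\leq2$, which forces $l'=l$ and $i'=i$, because distinct $s_l$ have distance at least $3$ modulo $M$.
Hence $xz\in v_{i,l}y+G$.
On the other hand, $yv_{i',l'}\in R$ for all $i',l'$, and so
\[
zx\in\sum_{j'}w_kRw_{j'}^*\subseteq w_kRw_k^*+G.
\]
Subtracting proves the claim.

Every $b\in A$ is the sum of the elements $v_{i,l}\big(v_{i,l}^*t^{-1}b\chi_j(h)\big)$ with $l\geq1$.
The claim therefore gives $A=H+\sum_kw_kRw_k^*$.
For $r\in R$ we have $w_irw_i^*=v_{i,0}(rw_i^*)$, so the claim also gives $w_iRw_i^*\subseteq H+w_kRw_k^*$ whenever $k\equiv i+2$.
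Since $M$ is odd, finitely many such steps lead from any index to the index $1$.
\end{proof}

\begin{lma}
\label{prp:Nonlinear}
For every $b\in A$, the element $a$ is similar to an element of $b+G+w_1Bw_1^*$.
\end{lma}
\begin{proof}
The space $G+w_1Bw_1^*$ is a finite sum of closed subspaces.
Let $V$ be their external direct sum and let $\sigma\colon V\to A$ be the summation map.
Consider the smooth map
\[
\Psi\colon A\times A\times V\to A\times A,\qquad \Psi(y,z,v):=\big(y,\ \exp(-z)(x+y+\sigma(v))\exp(z)\big),
\]
with $x$ as in Lemma~\ref{prp:Linear}.
Its derivative at the origin is $(y,z,v)\mapsto(y,[x,z]+y+\sigma(v))$, which is surjective.
By Graves' theorem \cite{Gra50}, the image of $\Psi$ contains a neighborhood of $(0,x)$.

Proposition~\ref{prp:Cone} gives $x\in\cC(a)$, so this neighborhood contains $(\lambda b,\lambda a')$ for some $\lambda>0$ and some $a'$ similar to $a$.
Thus $a$ is similar to $b+\lambda^{-1}(x+\sigma(v))$ for some $v\in V$.
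Since $x\in G$, the result follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{prp:Fillmore}]
Set $J:=\{-20,\ldots,0,1\}$.
We identify a $J\times J$ matrix $(b_{ij})$ over $\overline{cAc}$ with $\sum w_ib_{ij}w_j^*\in A$.
Matrices with zero diagonal belong to $\Off(h_\eta)$.
Denote the last index of $J$ by $*$, and split the others into seven consecutive triples.
Within a triple we relabel the indices as $1,2,3$, and we write $e_{ij}$ for the matrix units.
Let $\Lambda$ be the sum, over the seven triples, of $c(e_{31}+e_{*1}+e_{*2})$.

For $i\in J$, choose functions $\psi_i$ of $h$ with disjoint supports in the core of $U_1$, such that $\psi_i=1$ on an open neighborhood $N_i$ of $E_i$.
Set $d':=d-\sum_{i\neq j}\psi_id\psi_j$, so that $d'-d\in\Off(h_\eta)$.
By Lemma~\ref{prp:Nonlinear}, $a$ is similar to
\[
d'+y+\Lambda+re_{**}
\]
for some $y\in G$ and $r\in B$.
Applying traces gives $\tau(r)=0$ for all $\tau\in T(A)$.
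By Theorem~\ref{prp:NR}, $-r$ is a sum of seven commutators $[b,b']$ in $B$.
We assign one to each triple.

Claim: \emph{There is an upper unitriangular $u\in1+M_J(B)$ such that $u(\Lambda+re_{**})u^{-1}$ has zero diagonal.}

Recall that $c$ acts as a unit on $B$.
For each triple, set $s:=b'(1-b)$, and conjugate by
\[
(1+be_{12})(1+se_{23}),\qquad\text{whose inverse is}\qquad 1-be_{12}-se_{23}.
\]
The diagonal entries of the triple become $(bs,-sb,0)$.
The entries $(*,1)$ and $(*,2)$ become $c$ and $c-b$, and the entry $(*,*)$ is unchanged.
Next conjugate by $1+\sum(-bs\,e_{1*}+b'b\,e_{2*})$, where the sum is over the triples.
This adds $-bs$ to the entry $(1,1)$ and $b'b(1-b)=sb$ to the entry $(2,2)$ of each triple, so both vanish.
Each triple adds
\[
bs-(1-b)b'b=bb'-b'b
\]
to the entry $(*,*)$, which therefore vanishes as well.
This proves the claim.

It remains to check that $uyu^{-1}$ and $ud'u^{-1}-d'$ belong to $\Off(h_\eta)$.
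Multiplication by $u^{\pm1}$ affects only rows or columns in $\bigcup_{i\in J}E_i$, and keeps them in that set.
This set lies in the core of $U_1$, so $uyu^{-1}\in\Off(h_\eta)$ by the definition of $G$.

For $j\in J$ we have
\[
w_j^*d'=w_j^*d\Big(1-\sum_{i\neq j}\psi_i\Big),\qquad d'w_j=\Big(1-\sum_{i\neq j}\psi_i\Big)dw_j.
\]
Both $u-1$ and $u^{-1}-1$ are strictly upper triangular.
Hence $ud'u^{-1}-d'$ is a sum of terms
\[
w_izw_j^*d',\qquad d'w_kz'w_l^*,\qquad w_izw_j^*d'w_kz'w_l^*,
\]
with $i<j$, $k<l$ and $z,z'\in B$.
The first has rows in $E_i$ and columns outside $N_i$.
The second has columns in $E_l$ and rows outside $N_l$.
The third vanishes unless $j=k$, in which case it lies in $A_h(E_i,E_l)$ with $i<l$.
All three belong to $\Off(h_\eta)$, as desired.
\end{proof}

\section{Off-diagonal linear equations}
\label{sec:Equations}

In this section, we construct tuples at which given linear equations are solvable off the diagonal, and at which a given polynomial has prescribed traces; see Proposition~\ref{prp:Tuples}.

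\medskip

Set $F:=\CC\langle x_1,\ldots,x_m\rangle$ and let $L=\sum_sf_s\otimes g_s\in F\otimes F$.
For $x\in A^m$, and for $X\in M_p^m$ and $Y\in M_q^m$, we define operators on $A$ and on the $p\times q$ matrices by
\[
L_x(y):=\sum_sf_s(x)\,y\,g_s(x),\qquad L_{X,Y}(y):=\sum_sf_s(X)\,y\,g_s(Y).
\]
The next lemma is a standard property of generic matrices.

\begin{lma}
\label{prp:Generic}
Let $L\neq0$.
If $p$ and $q$ are large enough, then $L_{X,Y}$ is invertible for $(X,Y)$ in a nonempty Zariski open subset of $M_p^m\times M_q^m$.
\end{lma}
\begin{proof}
Let $R_p$ be the algebra generated by invertible $u,v$ with $uv=e^{2\pi i/p}vu$ and by central indeterminates $t_{ijk}$, for $1\leq i\leq m$ and $0\leq j,k<p$.
It is a free module of finite rank over $K_p:=\CC[u^{\pm p},v^{\pm p},t_{ijk}]$, and its fiber at each maximal ideal is isomorphic to $M_p$.
Every tuple in $M_p^m$ is a specialization of the tuple $X^{(p)}$ with entries $\sum_{j,k}t_{ijk}u^jv^k$.

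Since $M_p$ satisfies no identity of degree less than $2p$, evaluation at $X^{(p)}$ is injective on polynomials of such degree.
For large $p,q$, the element $\sum_sf_s(X^{(p)})\otimes g_s(X^{(q)})$ of $R_p\otimes R_q^{\mathrm{op}}$ is therefore nonzero.
This ring is a domain, as one sees by comparing leading monomials.
Multiplication by our element thus has nonzero determinant over $K_p\otimes K_q$, so the element is invertible in some fiber $M_p\otimes M_q^{\mathrm{op}}$.
Hence $\det L_{X,Y}$ is a nonzero polynomial in $(X,Y)$.
\end{proof}

\begin{lma}
\label{prp:LocalGlobal}
Let $W$ be a compact metric space, let $D\subseteq C(W,M_N)$ be a \ca{} containing $C(W)$, and let $\pi\colon D\to A$ be a unital $*$-homomorphism.
Let $\gamma\in D^m$ and $\kappa\in C(W,\RR)$, and assume that $L_{\gamma(s),\gamma(t)}$ is invertible whenever $\kappa(s)\neq\kappa(t)$.
Then $L_{\pi(\gamma)}$ maps $A_{\pi(\kappa)}(S,T)$ onto itself for all disjoint compact $S,T\subseteq\RR$.
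\end{lma}
\begin{proof}
For closed $S',T'\subseteq W$, define $A(S',T')$ as before, using the action of $C(W)$ through $\pi$.
This closed subspace is invariant under $L_{\pi(\gamma)}$.
On it, left multiplication by $\pi(z)$ has norm at most $\max_{S'}\|z(\cdot)\|$, and similarly on the right.

Let $s\in\kappa^{-1}(S)$ and $t\in\kappa^{-1}(T)$.
Choose a polynomial $Q$ in one variable such that $Q(L_{\gamma(s),\gamma(t)})$ is the inverse of $L_{\gamma(s),\gamma(t)}$.
The operator $L_{\pi(\gamma)}Q(L_{\pi(\gamma)})-1$ is given by an element of the algebraic tensor product $D\otimes D^{\mathrm{op}}$ that vanishes at $(s,t)$.
It is therefore a finite sum of operators $y\mapsto\pi(z)y\pi(z')$, each with $z(s)=0$ or $z'(t)=0$.
Its norm on $A(S',T')$ is less than $1$ whenever $S'\times T'$ lies in a small enough neighborhood of $(s,t)$.
In that case $L_{\pi(\gamma)}$ maps $A(S',T')$ onto itself.

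By compactness and a partition of unity, $A_{\pi(\kappa)}(S,T)=A(\kappa^{-1}(S),\kappa^{-1}(T))$ is a finite sum of such spaces.
\end{proof}

\begin{prp}
\label{prp:Tuples}
Let $\cZ\subseteq A$ be a unital inclusion and let $\eta\in(0,1)$.
Let $\mathcal{L}\subseteq F\otimes F$ be a finite set of nonzero elements, let $P\in F$, and let $a\in A$ be admissible for $P$.
Then there are a uniform $h\in\cZ$ and $x\in A^m$ such that:
\begin{enumerate}
\item
We have $\tau(P(x))=\tau(a)$ for all $\tau\in T(A)$.
\item
For $L\in\mathcal{L}$ and disjoint compact $S,T\subseteq\RR$, the operator $L_x$ maps $A_{h_\eta}(S,T)$ onto itself.
\end{enumerate}
\end{prp}
\begin{proof}
We treat the case that $P$ is not cyclically constant, and indicate the other case at the end.

We note first that $\tr P$ is nonconstant on $M_p^m$ for large $p$.
Indeed, there is a word $x_{i_1}\cdots x_{i_\ell}$ with $\ell\geq1$ such that the coefficients in $P$ of its cyclic rotations have nonzero sum.
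If $X_i$ is the sum of the matrix units $e_{j,j+1}$ with $i_j=i$, where $j\in\ZZ/\ell\ZZ$, then $t^\ell$ has nonzero coefficient in $\tr P(tX)$.

Call two tuples of matrices $X,Y$ \emph{separated} if $L_{X,Y}$ and $L_{Y,X}$ are invertible for all $L\in\mathcal{L}$.
This condition is Zariski open, and it is unaffected by tensoring either tuple with an identity matrix.
Fix large coprime $p,q$, embed $Z_{p,q}$ into $\cZ$ as in (Z3), and let $h$ be the coordinate function.

\medskip

Step 1: \emph{A path of tuples.}
By Lemma~\ref{prp:Generic}, there are $X',X''\in M_p^m$ and $Y\in M_q^m$ such that $X'$ is separated from $X''$ and from $Y$, and $\tr P(X')\neq\tr P(X'')$.
Let $\lambda\mapsto X(\lambda)$ be an affine parametrization of the complex line through $X'$ and $X''$.
Then $X(\lambda)$ and $X(\mu)$ are separated exactly where some nonzero polynomial in $\lambda,\mu$ does not vanish.
Write this polynomial as $(\lambda-\mu)^\nu\Delta(\lambda,\mu)$, with $\Delta$ not identically zero on the diagonal.
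After translating the parameter, we may assume that $\Delta(0,0)\neq0$ and that $X(0)$ is separated from $Y$.

The set $N$ of those $\lambda$ for which $X(\lambda)$ is not separated from $X(0)$ is finite, and the polynomial $\varphi(\lambda):=\tr P(X(\lambda))$ is nonconstant.
Let $\Sigma$ be the finite set consisting of $\varphi(N)$ and the critical values of $\varphi$.
Choose $\delta\in(0,1)$ such that $\varphi(\delta)\notin\Sigma$ and
\begin{equation}
\label{eq:SepNear}
X(s)\text{ and }X(t)\text{ are separated for all distinct }s,t\in[0,\delta].
\end{equation}
The tuples in $(M_p\otimes M_q)^m$ that are separated from $X(0)$ form a Zariski open set, which is therefore path-connected.
It contains $X(\delta)\otimes1$ and $1\otimes Y$.
We obtain $\gamma\in Z_{p,q}^m$ such that $\gamma(t)=X(t)\otimes1$ for $t\leq\delta$, and $\gamma(t)$ is separated from $X(0)$ for $t\geq\delta$.

\medskip

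Step 2: \emph{Branches that adjust the traces.}
Choose $\RR$-linearly independent $\theta_1,\theta_2\in\CC$ such that the lines $\varphi(\delta)+\RR\theta_i$ avoid $\Sigma$.
Since $\varphi$ is a covering over $\CC\setminus\Sigma$, there is a continuous $\psi\colon\RR\theta_1\cup\RR\theta_2\to\CC\setminus N$ with
\[
\psi(0)=\delta,\qquad\varphi(\psi(w))=\varphi(\delta)+w.
\]

Let $I_1,I_2$ be disjoint open intervals with closures in $(1-\eta,1)$, and set $I:=I_1\cup I_2$.
The hereditary subalgebra of $A$ generated by $C_0(I,M_{pq})$ has the form $M_{pq}\otimes B_0$, where $B_0$ is the hereditary subalgebra generated by $C_0(I)e_{11}$.
Let $B_i\subseteq B_0$ be the one generated by $C_0(I_i)e_{11}$.
Then $B_1$ and $B_2$ are orthogonal, and both are full in $A$.
Write $1=\sum_jr_{ij}^*r_{ij}$ with $r_{ij}\in\overline{B_iA}$, and define
\[
\Theta_i\colon A\to B_i,\qquad\Theta_i(y):=\tfrac{1}{pq}\sum_jr_{ij}yr_{ij}^*.
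\]
Then $\tau(1\otimes\Theta_i(y))=\tau(y)$ for all $\tau\in T(A)$.

Given $\alpha\in\CC$, write $a-\alpha=\theta_1a_1+\theta_2a_2$ with $a_1,a_2$ self-adjoint, and set $c_\alpha:=\theta_1\Theta_1(a_1)+\theta_2\Theta_2(a_2)$.
This is a normal element of $B_0$ with spectrum in $\RR\theta_1\cup\RR\theta_2$, and $\tau(1\otimes c_\alpha)=\tau(a)-\alpha$.
Choose $R$ such that $\|c_\alpha\|\leq R$ whenever $|\alpha|\leq\|P(\gamma)\|$, and let $\Gamma$ be the part of $\RR\theta_1\cup\RR\theta_2$ of modulus at most $R$.

Let $W$ be obtained by gluing $\Gamma$ to $[0,1]$, identifying $0\in\Gamma$ with $\delta$.
Extend $\gamma$ to $W$ by $\gamma(w):=X(\psi(w))\otimes1$ for $w\in\Gamma$.
On the compact set $[\delta,1]\cup\Gamma$, all values of $\gamma$ are separated from $X(0)$.
Hence there is $\delta'\in(0,\delta)$ such that
\begin{equation}
\label{eq:SepFar}
\gamma(t)\text{ and }\gamma(w)\text{ are separated for all }t\in[0,\delta']\text{ and }w\in[\delta,1]\cup\Gamma.
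\end{equation}

\medskip

Step 3: \emph{The tuple in $A$.}
Choose a continuous $\rho\colon[0,1]\to[0,1]$ that maps $[0,1-\eta]$ linearly onto $[0,\delta']$ with $\rho(0)=0$, and satisfies $\rho\geq\delta'$ on $[1-\eta,1]$, $\rho=\delta$ on $I$, and $\rho(1)=1$.
Set $\alpha:=\int_0^1\tr P(\gamma(\rho(t)))\,dt$, so that $c_\alpha$ has spectrum in $\Gamma$.

Let $D$ consist of the functions in $C(W,M_{pq})$ whose restriction to $[0,1]$ lies in $Z_{p,q}$.
Define
\[
\pi\colon D\to A,\qquad\pi(z):=z\circ\rho+\big(z|_\Gamma-z(\delta)\big)(c_\alpha),
\]
where the second term is the element of $M_{pq}\otimes B_0$ given by entrywise functional calculus.
Since $z\circ\rho$ acts on $M_{pq}\otimes B_0$ as $z(\delta)\otimes1$, the map $\pi$ is a unital $*$-homomorphism.
Set $x:=\pi(\gamma)$.
We have $\tr P(\gamma(w))-\tr P(\gamma(\delta))=w$ for $w\in\Gamma$, and therefore
\[
\tau(P(x))=\alpha+\tau(1\otimes c_\alpha)=\tau(a).
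\]
This proves~(1).

Define $\kappa(t):=(1-\eta)\min(t/\delta',1)$ on $[0,1]$, and $\kappa:=1-\eta$ on $\Gamma$.
Then $\pi(\kappa)=h_\eta$.
If $\kappa(s)\neq\kappa(t)$, then one of $s,t$ lies in $[0,\delta']$, so $\gamma(s)$ and $\gamma(t)$ are separated by \eqref{eq:SepNear} or \eqref{eq:SepFar}.
Now~(2) follows from Lemma~\ref{prp:LocalGlobal}.

\medskip

If $P$ is cyclically constant, then~(1) holds for every $x$.
To obtain~(2), apply the case just proved to the polynomial $x_1$ in place of $P$.
\end{proof}

\section{The Waring problem}
\label{sec:Waring}

In this section, we combine the last two sections to prove Theorem~\ref{thmB}.
We use throughout that the image of a polynomial is invariant under similarity.

\begin{thm}
\label{prp:DegreeOne}
Let $A$ be regular, and let $f$ be a polynomial that has degree one in some variable.
Then $f(A)$ contains every nowhere scalar element that is admissible for $f$.
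\end{thm}
\begin{proof}
Say that the variable is $x_1$.
Write $f=f_0+\sum_{s\geq1}f_sx_1g_s$, where $f_0$, $f_s$ and $g_s$ do not involve $x_1$.
Then $L:=\sum_{s\geq1}f_s\otimes g_s$ is nonzero.

Let $a$ be nowhere scalar and admissible.
Take $\cZ$ and $\eta$ from Theorem~\ref{prp:Fillmore}, and then take $h$ and $x$ from Proposition~\ref{prp:Tuples}, applied with $\mathcal{L}=\{L\}$ and $P=f$.
By Theorem~\ref{prp:Fillmore}, $a$ is similar to $f(x)+b$ for some $b\in\Off(h_\eta)$.
There is $y\in A$ with $L_x(y)=b$, and then $f(x)+b=f(x_1+y,x_2,\ldots,x_m)$.
\end{proof}

For general polynomials we split the off-diagonal part into an upper and a lower triangular part, as is done for matrices in \cite{BV25}.

\begin{thm}
\label{prp:Waring}
Let $A$ be regular, and let $f,g$ be nonconstant polynomials in disjoint sets of variables.
Then $f(A)+g(A)$ contains every nowhere scalar element that is admissible for $f+g$.
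\end{thm}
\begin{proof}
We proceed as in the previous proof, now with $P=f+g$ and
\[
\mathcal{L}=\{f\otimes1-1\otimes f,\ g\otimes1-1\otimes g\}.
\]
We find that the given element is similar to $f(x)+g(x)+b$ with $b\in\Off(h_\eta)$.

For $\sigma>0$, set $S_i:=[(i-1)\sigma,(i+1)\sigma]$ and
\[
N_r^\pm:=\sum_{\pm(j-i)\geq r}A_{h_\eta}(S_i,S_j).
\]
If $\sigma$ is small enough, a partition of unity gives $b=b_++b_-$ with $b_\pm\in N_3^\pm$.
It suffices to show that $f(x)+b_+$ is similar to $f(x)$, and that $g(x)+b_-$ is similar to $g(x)$.
The two arguments are symmetric, and we give the first.

Since $S_i\cap S_j=\emptyset$ for $|i-j|\geq3$, we have $N_r^+N_3^+\subseteq N_{r+1}^+$.
Moreover, $N_r^+=0$ for large $r$.
By Proposition~\ref{prp:Tuples}(2), the map $y\mapsto[f(x),y]$ sends $N_r^+$ onto itself for each $r\geq3$.
We can thus choose $y_r\in N_r^+$ recursively with
\[
[f(x),y_3]=b_+,\qquad[f(x),y_{r+1}]=y_rb_+.
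\]
The finite sum $y:=\sum_{r\geq3}y_r$ lies in $N_3^+$ and is therefore nilpotent.
It satisfies $[f(x),y]=(1+y)b_+$.
This says that $(1+y)^{-1}f(x)(1+y)=f(x)+b_+$, as desired.
\end{proof}

\begin{rmk}
\label{rmk:Sharp}
Two summands are needed in general.
Every element is admissible for $x_1^2$, but a unitary whose $K_1$-class is not divisible by $2$ is not a square.
The canonical generators of $C^*_\lambda(\mathbb{F}_2)$ are examples.
\end{rmk}

\section{Multilinear polynomials}
\label{sec:Multilinear}

In this section, we show that a multilinear polynomial that is not a sum of commutators takes the value $1$ on $\cZ$; see Proposition~\ref{prp:Unit}.
This completes the proof of Theorem~\ref{thmA}.

\medskip

Matrix solutions of $f=1$ can be built from matrices that commute up to roots of unity.
This method is used in \cite{DK16,Vit26}, and the next lemma is close to \cite[Lemma~4.1]{Vit26}.
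Our additional task is to join two solutions of coprime sizes by a path of solutions.
We write $\mu_p$ for the group of $p$-th roots of unity.

\begin{lma}
\label{prp:Roots}
Let $R\in\CC[t_1,\ldots,t_k]$ satisfy $R(1,\ldots,1)\neq0$.
Then $R$ has no zero in $\mu_p^k$ for all sufficiently large primes $p$.
\end{lma}
\begin{proof}
Let $K$ be the field generated by the coefficients of $R$.
The algebraic numbers in $K$ form a number field.
If $p$ is unramified in it, then the cyclotomic polynomial $\Phi_p$ is irreducible over $K$.
Suppose that $R(\zeta^{a_1},\ldots,\zeta^{a_k})=0$ for a primitive $p$-th root of unity $\zeta$.
Reducing $R(t^{a_1},\ldots,t^{a_k})$ modulo $t^p-1$ gives a polynomial of degree less than $p$ that vanishes at $\zeta$ but not at $1$.
It is a nonzero multiple of $\Phi_p$, and so it has $p$ terms.
This is impossible once $p$ exceeds the number of terms of $R$.
\end{proof}

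\begin{prp}
\label{prp:Unit}
Let $f=\sum_{\sigma\in S_m}\lambda_\sigma x_{\sigma(1)}\cdots x_{\sigma(m)}$, and assume that $f$ is not a sum of commutators.
Then $1\in f(\cZ)$.
\end{prp}
\begin{proof}
We may assume that $m\geq2$.
Let $\theta=(\theta_{ij})_{1\leq i<j<m}$ be nonzero scalars.
Say that a tuple $V$ of invertible matrices has \emph{type $\theta$} if $V_jV_i=\theta_{ij}V_iV_j$ for $i<j<m$, and $V_1\cdots V_m=1$.
Types multiply under entrywise tensor products of tuples.

Given $\sigma$, rotate the word $\sigma(1)\cdots\sigma(m)$ so that it ends in $m$, and let $\theta^\sigma$ be the product of the $\theta_{ij}$ over the inversions of the rotated word.
Then $V_{\sigma(1)}\cdots V_{\sigma(m)}=\theta^\sigma1$ for $V$ of type $\theta$.
For $z=(z_1,\ldots,z_{m-1})$, let $z^\sigma$ be the product of those $z_i$ for which $i$ precedes $m$ in the unrotated word.
Set
\[
c(\theta,z):=\sum_\sigma\lambda_\sigma\theta^\sigma z^\sigma.
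\]
The monomial $\theta^\sigma$ determines $\sigma$ up to rotation.
Since $f$ is not a sum of commutators, the polynomial $c(\cdot,1)$ is therefore nonzero.
If $V$ has type $\theta$ and $c(\theta,1)\neq0$, then dividing $V_m$ by $c(\theta,1)$ gives a solution $\widehat{V}$ of $f=1$.

Let $p$ be a prime and assume that all $\theta_{ij}$ lie in $\mu_p$.
On $\ell^2((\ZZ/p\ZZ)^{m-1})$, define
\[
U_i^\theta\delta_g:=\Big(\prod_{j<i}\theta_{ji}^{g_j}\Big)\delta_{g+e_i}\quad\text{for } i<m,\qquad U_m^\theta:=(U_1^\theta\cdots U_{m-1}^\theta)^{-1}.
\]
This tuple has type $\theta$.

Claim: \emph{Let $V$ have type $\omega$, and assume that $c(\theta\omega,z)c(\omega,z)\neq0$ for all $z\in\mu_p^{m-1}$.
Then $\widehat{U^\theta\otimes V}$ and $\widehat{1\otimes V}$ are joined by a path of solutions of $f=1$.}

Let $\mathcal{D}$ be the algebra of diagonal matrices and set $\mathcal{X}_i:=\mathcal{D}U_i^1=\mathcal{D}U_i^\theta$.
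For $X_i\in\mathcal{X}_i$, we have
\[
f(X_1\otimes V_1,\ldots,X_m\otimes V_m)=\Big(\sum_\sigma\lambda_\sigma\omega^\sigma X_{\sigma(1)}\cdots X_{\sigma(m)}\Big)\otimes1\in\mathcal{D}\otimes1.
\]
For fixed $X_1,\ldots,X_{m-1}$, this is a linear map $\mathcal{X}_m\to\mathcal{D}$ between spaces of equal dimension.
The tuples $(X_1,\ldots,X_{m-1})$ for which it is invertible form a Zariski open, hence path-connected, set $\Omega$.
Over $\Omega$, the equation $f=1$ has a unique solution $X_m$, which varies continuously.

For $z\in\mu_p^{m-1}$, let $\chi_z\in\mathcal{D}$ be multiplication by $g\mapsto\prod_iz_i^{-g_i}$.
These matrices form a basis of $\mathcal{D}$, and $U_i^\theta\chi_z=z_i\chi_zU_i^\theta$ for $i<m$.
If $X_i=U_i^\theta$ for $i<m$, our linear map therefore sends $\chi_zU_m^\theta$ to $c(\theta\omega,z)\chi_z$, and so it is invertible.
The same holds with $1$ in place of $\theta$.
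A path in $\Omega$ now joins $\widehat{U^\theta\otimes V}$ to $\widehat{U^1\otimes V}$.

Finally, the $U_i^1$ commute, so they have commuting logarithms $H_i$ for $i<m$.
Set $H_m:=-\sum_{i<m}H_i$.
The tuples $(\exp(tH_i)\otimes V_i)_i$ have type $\omega$, and they join $1\otimes V$ to $U^1\otimes V$.
This proves the claim.

\medskip

Some coefficient of $c(\cdot,z)$ is a polynomial in $z$ that does not vanish at $1$.
By Lemma~\ref{prp:Roots}, we can fix a prime $p$ such that the polynomial $c(\cdot,z)$ is nonzero for every $z\in\mu_p^{m-1}$.
Since $c$ has degree at most one in each variable, there is $\theta$ with entries in $\mu_p$ and $c(\theta,1)\neq0$.
For every sufficiently large prime $q>p$, the following hold:
\begin{itemize}
\item
There is $\omega$ with entries in $\mu_q$ such that $c(\theta\omega,z)c(\omega,z)\neq0$ for all $z\in\mu_p^{m-1}$.
Indeed, the product of these expressions is a nonzero polynomial in $\omega$.
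\item
We have $c(\theta\omega,z)c(\theta,z)\neq0$ for all $\omega$ and $z$ with entries in $\mu_q$.
This is Lemma~\ref{prp:Roots}, applied to $(\omega,z)\mapsto c(\theta\omega,z)$.
\end{itemize}
Let $V^\omega$ be defined like $U^\theta$, with $q$ in place of $p$.
Applying the claim in each tensor factor, we join $\widehat{U^\theta\otimes V^\omega}$ both to $\widehat{1\otimes V^\omega}$ and to $\widehat{U^\theta\otimes1}$.
The combined path is a solution of $f=1$ in $Z_{p^{m-1},q^{m-1}}$, and this algebra embeds unitally into $\cZ$.
\end{proof}

\begin{thm}
\label{prp:LK}
Let $A$ be a simple, regular \ca, and let $f$ be a nonzero multilinear polynomial.
\begin{enumerate}
\item
If $f$ is not a sum of commutators, then $f(A)=A$.
\item
If $f$ is a sum of commutators and $T(A)\neq\emptyset$, then $f(A)=\bigcap_{\tau\in T(A)}\ker\tau$.
\item
If $f$ is a sum of commutators and $T(A)=\emptyset$, then $f(A)$ is either $A$ or $(A\setminus\CC1)\cup\{0\}$.
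\end{enumerate}
\end{thm}
\begin{proof}
Since $A$ is simple, Theorem~\ref{prp:DegreeOne} shows that the nonscalar values of $f$ are exactly the nonscalar admissible elements.
The scalar values form either $\{0\}$ or $\CC1$.
In case~(1), they form $\CC1$ by Proposition~\ref{prp:Unit}.
In case~(2), no nonzero scalar is admissible.
\end{proof}

\begin{cor}
\label{prp:Xi}
Let $A$ be regular and let $f$ be a nonzero multilinear polynomial.
Then every element that is admissible for $f$ is a sum of two values of $f$.
In particular, $\xi(A)\leq2$.
If $A$ is also simple, then $\xi(A)=1$.
\end{cor}
\begin{proof}
Let $a$ be admissible, and choose a nonzero $z$ of trace zero in a unital copy of $\cZ$.
Since $\cZ$ embeds isometrically into every nonzero quotient of $A$, both $a+tz$ and $-tz$ are nowhere scalar once $t\dist(z,\CC1)>\|a\|$.
Both are admissible, so they lie in $f(A)$ by Theorem~\ref{prp:DegreeOne}.

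The polynomial $[x_1,x_2][x_3,x_4]$ is not a sum of commutators, because it contains $x_1x_2x_3x_4$ but no other rotation of this word.
The statements about $\xi(A)$ now follow from the first part and from Theorem~\ref{prp:LK}(1).
\end{proof}

\section{Outlook}

Our results do not settle the L'vov--Kaplansky conjecture for matrices of a fixed size, since the proofs use matrices that are large compared to $f$.
They also leave some questions about \ca{s}.

In the nonsimple case, Theorem~\ref{prp:DegreeOne} says nothing about elements that become scalar in a quotient, and so Corollary~\ref{prp:Xi} may not be optimal.

\begin{qst}
Let $A$ be unital and $\cZ$-stable.
Is every multilinear polynomial that is not a sum of commutators surjective on $A$?
In particular, is $\xi(A)=1$?
\end{qst}

Theorems~\ref{prp:DegreeOne} and~\ref{prp:Waring} give two classes of polynomials that attain every admissible, nowhere scalar element: those of degree one in some variable, and sums of two nonconstant polynomials in disjoint variables.
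Remark~\ref{rmk:Sharp} shows that $K$-theory can be an obstruction for other polynomials.

\begin{qst}
Which polynomials attain every admissible, nonscalar element of every simple, regular \ca?
\end{qst}

\end{document}
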